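# A short proof of absolute continuity for the subcritical almost Mathieu operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of Avila's theorem: for every irrational frequency and every phase, the spectral measures of the almost Mathieu operator are absolutely continuous if and only if the coupling is subcritical. One argument covers all frequencies and phases. It uses no localization or reducibility theorem, no KAM scheme and no periodic approximants, and its deepest input is classical Kotani theory. The main tool is an exact identity between the Weyl functions of the operator and of its Aubry dual at the four reflection-symmetric phases.

## 1. Introduction

The almost Mathieu operator acts on $\ell^2(\mathbb Z)$ by
$$(H_{\lambda,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+2\lambda\cos 2\pi(\theta+n\alpha)\,u_n .$$

**Theorem.** *Let $\lambda\ne0$, $\alpha\in\mathbb R\setminus\mathbb Q$ and $\theta\in\mathbb R$. All spectral measures of $H_{\lambda,\alpha,\theta}$ are absolutely continuous if $|\lambda|<1$, and all are singular if $|\lambda|\ge1$.*

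### Previous work

Singularity for $|\lambda|\geq1$ follows from [H, L, LS, AK]. For $|\lambda|<1$, absolute continuity was proved

- for almost all $\alpha$ and $\theta$ by Jitomirskaya [J];
- for Diophantine $\alpha$ and all $\theta$ by Avila and Jitomirskaya [AJ];
- for all $\alpha$ and almost all $\theta$ by Avila and Damanik [AD];
- in full by Avila [A1].

The proof in [A1] consists of two independent arguments, according to whether $\alpha$ is exponentially well approximated by rationals. If it is not, the proof uses the almost localization theorem of [AJ], the corona theorem, approximate conjugacies, two-sided bounds on the density of states, and estimates of rotation numbers. If it is, the proof uses the periodic approximation estimates of [AD] and a cancellation between phases. Both arguments rely on the theorem of Bourgain and Jitomirskaya [BJ] that the Lyapunov exponent vanishes on the spectrum.

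The later approach to subcritical operators goes through the almost reducibility theorem [A2, A3, G], which is itself deep. I know of no earlier proof of the full theorem that avoids this machinery.

### What is new

The theorem is Avila's, and the contribution here is the proof. It makes no arithmetic case distinction and uses none of the results just listed. The vanishing of the Lyapunov exponent on the spectrum and the zero measure of the critical spectrum are proved along the way. The method is specific to the cosine potential, so it does not give the extensions to other potentials found in [A1].

The plan for $|\lambda|<1$ is as follows, with $q$ any large continued fraction denominator of $\alpha$.

1. By Kotani theory, the singular mass near an energy is controlled by the harmonic measure of the spectral gaps (Lemma 5).
2. An exact identity bounds this harmonic measure by the sum of the normalized arguments of four Weyl functions of the dual operator (Proposition 1).
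3. These four functions are exponentially close to rational functions of degree $O(q)$. Their normalized arguments are therefore close to $0$ or $1$ outside $O(q)$ exponentially short intervals (Proposition 2).
4. A lower bound on the imaginary part of the original Weyl function rules out the value $1$. It also shows that the short intervals carry little mass (Proposition 4).

Several ideas come from earlier work. Avron, van Mouche and Simon [AMS] used even and odd traces to compute the measure of the spectrum at rational frequencies. Gorodetski and Kleptsyn [GK] developed this into a formula involving the same four reflected traces that appear below, and showed that their combination changes sign under duality. Such traces are also familiar for rotation algebras [BEEK]. Proposition 1 transforms each of the four traces separately and reads the result as an identity of bounded harmonic functions.

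Lemma 5 is an elementary quantitative counterpart of a theorem of Poltoratski and Remling [PR]. The growth estimate in Proposition 2 follows an idea of Jitomirskaya and Last [JL]. Truncating a dual solution to obtain an approximate Bloch wave is an idea of [AJ].

## 2. Notation and standard facts

Replacing $\theta$ by $\theta+\frac12$ changes the sign of $\lambda$. So we may fix $a,b>0$, with $|\lambda|=b/a$, and study
$$(H_\theta u)_n=a(u_{n+1}+u_{n-1})+v(\theta+n\alpha)u_n,\qquad v(\theta)=2b\cos2\pi\theta .$$
**A hat means that $a$ and $b$ are interchanged.** Constants $c,C>0$ depend only on $a$ and $b$. We write $e(x)=e^{2\pi ix}$ and use the Hilbert–Schmidt norm on matrices. Thus $\|X^{-1}\|=\|X\|$ on $SL(2,\mathbb C)$.

Let $\mu_\theta$ be the spectral measure of $\delta_0$, let $\mu_\theta^{\rm s}$ be its singular part, and put
$$G_\theta(z)=\int\frac{d\mu_\theta(x)}{x-z}.$$
The spectral measure of $\delta_n$ is $\mu_{\theta+n\alpha}$, so it suffices to prove the theorem for all the measures $\mu_\theta$.

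A Herglotz function is a holomorphic self-map of the upper half-plane $\mathbb C_+$. We take its argument in $(0,\pi)$. Its boundary values exist and are finite and nonzero almost everywhere. The absolutely continuous part of $\mu_\theta$ has density $\pi^{-1}\operatorname{Im}G_\theta(x+i0)$. For $z=E+i\varepsilon$, harmonic measure is
$$d\omega_z(x)=\frac{\varepsilon\,dx}{\pi|x-z|^2}.$$
A bounded harmonic function is the $\omega_z$-integral of its boundary values.

The transfer matrices at energy $z$ are
$$A(\theta)=\begin{pmatrix}(z-v(\theta))/a&-1\\1&0\end{pmatrix},\qquad A_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta).$$
Their Lyapunov exponent is $L=L(z)=\lim_n\frac1n\int_0^1\log\|A_n\|\,d\theta$. The letter $q$ always denotes a continued fraction denominator of $\alpha$.

We use four standard facts.

**(F1) The spectrum.** All $H_\theta$ and $\hat H_\theta$ have the same spectrum $\Sigma\subset[-2a-2b,2a+2b]$ (Aubry duality [AS]). For each $E\in\Sigma$ there are $x\in\mathbb R$ and a solution of $\hat H_x\phi=E\phi$ with $\phi_0=1=\sup_n|\phi_n|$.

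To recall why the last statement holds, note that $(\hat H_0-E-i\varepsilon)^{-1}$ is a symmetric matrix of operator norm $1/\varepsilon$. By Schur's test, one of its rows has $\ell^1$ norm greater than $1/(2\varepsilon)$. This gives a nonzero $\psi\in\ell^2$ with $\|(\hat H_0-E)\psi\|_\infty\le3\varepsilon\|\psi\|_\infty$. Translate its maximum to the origin, normalize, and let $\varepsilon\to0$ along a subsequence.

**(F2) Growth.** For fixed $z$, subadditivity and unique ergodicity [F] give
$$nL\le\int_0^1\log\|A_n\|\,d\theta\le\sup_\theta\log\|A_n(\theta)\|=nL+o(n).$$
The $n$-th Fourier coefficient of the upper left entry of $A_n$ has modulus $(b/a)^n$. Hence $\sup_\theta\|A_n\|\ge(b/a)^n$, which yields Herman's bound $L\ge\log(b/a)$.

**(F3) Sampling.** Any $q$ consecutive points of an orbit of the rotation by $\alpha$ are $\frac1{2q}$-separated and come within $\frac3{2q}$ of every point of $\mathbb R/\mathbb Z$. Let $F$ be a vector- or matrix-valued trigonometric polynomial of degree at most $q/20$. Bernstein's inequality gives $\|F'\|\le\frac{\pi q}{10}\sup\|F\|$. Since $3\pi/20<1/2$,
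$$\max_{0\le j<q}\|F(\theta+j\alpha)\|\ge\tfrac12\sup\|F\|\qquad\text{for every }\theta.$$

**(F4) Kotani's theorem** [S]. For almost every $\theta$, we have $\operatorname{Re}G_\theta(E+i0)=0$ for Lebesgue almost every $E$ with $L(E)=0$.

### Weyl functions

Let $z=E+i\varepsilon\in\mathbb C_+$. In estimates involving $c$ or $C$ we assume $|E|\le2a+2b$ and $\varepsilon\le1$.

Let $u$ be the nonzero solution of $H_\theta u=zu$ that is square summable at $+\infty$. Put $w_n=(u_n,u_{n-1})^T$, so that $w_{n+1}=A(\theta+n\alpha)w_n$, and normalize by $|w_1|=1$. Define
$$m_\theta=-\frac{u_1}{u_0},\qquad \kappa_\theta=\frac{\operatorname{Im}m_\theta}{1+|m_\theta|^2}=-\operatorname{Im}(u_1\bar u_0).$$
Summation by parts gives $a\kappa_\theta=\varepsilon\sum_{n\ge1}|u_n|^2$. Since $|u_0|\le C(|u_1|+|u_2|)$,
$$c\varepsilon\le c\varepsilon\sum_{n\ge1}|w_n|^2\le\kappa_\theta\le\tfrac12. \tag{1}$$
As $v$ is even, the usual formula for the Green function reads
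$$-1/G_\theta=z-v(\theta)+am_\theta+am_{-\theta},\qquad\text{so}\quad |G_\theta|\le C/\kappa_\theta. \tag{2}$$

We also use two transforms of $m_\theta$:
$$f_{0,\theta}=z-v(\theta)+2am_\theta=\frac{(z-v(\theta))u_0-2au_1}{u_0},\qquad f_{1,\theta}=\frac{1+m_\theta}{1-m_\theta}=\frac{u_0-u_1}{u_0+u_1}.$$
Each is a quotient $\Lambda_1(w_1)/\Lambda_2(w_1)$ of linear forms with bounded coefficients. In both cases, direct computation gives $\operatorname{Im}\big(\Lambda_1(w_1)\overline{\Lambda_2(w_1)}\big)\ge c\kappa_\theta$. So the $f_{s,\theta}$ are Herglotz functions, and
$$|\Lambda_1(w_1)|,\ |\Lambda_2(w_1)|,\ \sin\arg f_{s,\theta}\ \ge\ c\kappa_\theta. \tag{3}$$

For $M\ge2$, define $f^M_{s,\theta}$ in the same way from the solution with $u_{M+1}=0$. This solution satisfies (1) with the sum taken over $1\le n\le M$. The function $f^M_{s,\theta}$ is a real rational Herglotz function of degree at most $M+1$, and it tends to $f_{s,\theta}$ on $\mathbb C_+$ as $M\to\infty$.

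## 3. The duality identity

For $j=(s,t)\in\{0,1\}^2$, put $\theta_j=(t-s\alpha)/2$ and $f_j=f_{s,\theta_j}$. The operator $H_{\theta_j}$ commutes with the reflection $R\delta_n=\delta_{s-n}$. Define four harmonic functions from $\mathbb C_+$ to $(0,1)$, and their sum, by
$$\xi_{00}=1-\frac{\arg f_{00}}\pi,\qquad \xi_j=\frac{\arg f_j}{\pi}\quad(j\ne00),\qquad S=\sum_j\xi_j .$$

**Proposition 1.** *For each $j$, everywhere on $\mathbb C_+$,*
$$\xi_j=\hat\xi_j+\tfrac12(1-\hat S). \tag{4}$$
*Moreover,*
$$\omega_z(\mathbb R\setminus\Sigma)\le\hat S(z). \tag{5}$$

*Proof.* We expand $\log f_j$ at infinity and compare its coefficients with those of the dual.

Let $H_M$ be the restriction of $H_{\theta_j}$ to $[s-M,M]$, and let $H_M^+$ and $H_M^-$ be its even and odd parts under $R$. Take the solution with $u_{M+1}=0$ and $u_M=a^M$. Then the numerator and denominator in the definition of $f_j^M$ are the characteristic polynomials of $H_M^+$ and $H_M^-$. Indeed, they are monic of the right degrees and express the even and odd boundary conditions at the centre. Thus, for $z\in\mathbb C_+$ with $|z|>2a+2b$,
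$$\log f_j^M(z)=\log\frac{\det(z-H_M^+)}{\det(z-H_M^-)}=(1-s)\log z-\sum_{d\ge1}\frac{\operatorname{tr}(RH_M^d)}{d\,z^d}.$$
Since $H_M$ is tridiagonal, $|\operatorname{tr}(RH_M^d)|\le(d+1)(2a+2b)^d$, and this trace is independent of $M$ for large $M$. Letting $M\to\infty$ gives
$$\log f_j(z)=(1-s)\log z-\sum_{d\ge1}\frac{T_j(d)}{d\,z^d},\qquad T_j(d)=\sum_n\langle\delta_{s-n},H_{\theta_j}^d\delta_n\rangle. \tag{6}$$

To compute $T_j(d)$, introduce the operators
$$W_{k,l}\delta_n=e\big(l(\theta+(n+k/2)\alpha)\big)\delta_{n+k}.$$
They satisfy
$$H_\theta=a(W_{1,0}+W_{-1,0})+b(W_{0,1}+W_{0,-1}),\qquad W_{k,l}W_{k',l'}=e^{\pi i\alpha(lk'-kl')}W_{k+k',l+l'}.$$
For fixed $d$, we therefore have a finite expansion $H_\theta^d=\sum\beta_{k,l}W_{k,l}$ with coefficients independent of $\theta$. The rotation $(k,l)\mapsto(-l,k)$ preserves the multiplication rule and takes $H_\theta$ to $\hat H_\theta$. Hence $\hat H_\theta^d=\sum\beta_{k,l}W_{-l,k}$.

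At $\theta=\theta_{st}$, the sum $\sum_n\langle\delta_{s-n},W_{k,l}\delta_n\rangle$ only involves $n+k/2=s/2$. It equals $(-1)^{tl}$ if $k\equiv s\pmod2$, and zero otherwise. Let $\Phi_{st}$ be the sum of the $\beta_{k,l}$ over $(k,l)\equiv(s,t)\pmod 2$. Then
$$T_{st}=\Phi_{s0}+(-1)^t\Phi_{s1},\qquad \hat T_{st}=\Phi_{0s}+(-1)^t\Phi_{1s}.$$
Set $D_d=\Phi_{10}-\Phi_{01}$. Set $\sigma_{00}=-1$, and $\sigma_j=1$ for the other three $j$. The last display gives
$$\sigma_j(T_j-\hat T_j)=D_d\quad\text{for each }j,\qquad \sum_j\sigma_j\hat T_j=-2D_d.$$

Substitute this in (6). The terms in $\log z$ cancel, and we obtain
$$\sigma_j(\log f_j-\log\hat f_j)=-\sum_{d\ge1}\frac{D_d}{d\,z^d}=-\frac12\sum_i\sigma_i\log\hat f_i. \tag{7}$$
The two outer expressions agree on all of $\mathbb C_+$ by analyticity. Taking imaginary parts gives (4).

Almost everywhere on $\mathbb R\setminus\Sigma$, the functions $G_\theta$ and $\hat G_\theta$ are real and nonzero. By (2), $m_\theta$ and $\hat m_\theta$ are then real, so $\xi_j,\hat\xi_j\in\{0,1\}$. By (4), $\hat S$ is an odd integer there. Since $\hat S\ge0$, its boundary values dominate the indicator of $\mathbb R\setminus\Sigma$. This proves (5). ∎

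## 4. Supercritical Weyl functions are nearly rational

When $a\ne b$, put
$$\gamma=|\log(b/a)|,\qquad \varepsilon_q=e^{-\gamma q/1000},\qquad r_q=\varepsilon_q^{1/5}.$$

**Proposition 2.** *Suppose $b>a$. For every $\theta$, every $s\in\{0,1\}$ and all large $q$, there is a set $Z\subset\mathbb R$ of at most $4q+2$ points with the following property. If $|E|\le 2a+2b$ and $\operatorname{dist}(E,Z)\ge r_q$, then*
$$\operatorname{dist}\Big(\tfrac1\pi\arg f_{s,\theta}(E+i\varepsilon_q),\ \{0,1\}\Big)\le C\varepsilon_q^{4/5}.$$

*Proof.* Write $\varepsilon=\varepsilon_q$, $z=E+i\varepsilon$, $\theta'=\theta+\alpha$ and $\ell=\lfloor q/20\rfloor$. By (F2) and (F3), there is $0\le j<q$ with
$$\tfrac12e^{\gamma\ell}\le\|A_\ell(\theta'+j\alpha)\|\le\|A_{j+\ell}(\theta')\|\,\|A_j(\theta')\|.$$
So $\|A_n(\theta')\|\ge ce^{\gamma q/40}=c\varepsilon^{-25}$ for some $n<2q$.

Let $w_k$ and $\tilde w_k$ be the normalized solution vectors defining $f=f_{s,\theta}$ and $\tilde f=f^{2q}_{s,\theta}$. By (1), $A_n(\theta')$ maps both $w_1$ and $\tilde w_1$ to vectors of length at most $C\varepsilon^{-1/2}$. Cramer's rule gives
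$$|\det(w_1,\tilde w_1)|\le \frac{C\varepsilon^{-1/2}}{\|A_n(\theta')\|}\le\varepsilon^2.$$
Thus a scalar multiple of $\tilde w_1$ lies within $\varepsilon^2$ of $w_1$. By (1) and (3), $\tilde f(z)/f(z)=1+O(\varepsilon)$. Hence $\arg\tilde f(z)=\arg f(z)+O(\varepsilon)$.

Let $Z$ be the set of zeros and poles of $\tilde f$. If $\operatorname{dist}(E,Z)\ge r_q$, the boundary value of $\pi^{-1}\arg\tilde f$ is constantly $0$ or constantly $1$ on $(E-r_q,E+r_q)$. The complement of this interval has $\omega_z$-measure at most $\varepsilon/r_q=\varepsilon^{4/5}$, and the claim follows. ∎

## 5. Approximate Bloch waves

When the Lyapunov exponent is positive, a bounded solution is exponentially small at most sites. This follows from (F2) alone.

**Lemma 3.** *Fix $E\in\mathbb R$ with $L=L(E)>0$. For large $\ell$ there is a set $\mathcal B_\ell\subset\mathbb R/\mathbb Z$, consisting of at most $8\ell$ arcs of total length $o(1)$, such that*
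$$|w|\le e^{-L\ell/3}\big(|A_\ell(\theta)w|+|A_\ell(\theta-\ell\alpha)^{-1}w|\big)\qquad(\theta\notin\mathcal B_\ell,\ w\in\mathbb C^2).$$

*Proof.* Put $X=A_\ell(\theta-\ell\alpha)$ and $Y=A_\ell(\theta)$, and let $\mathcal B_\ell=\{\theta:\|YX\|<e^{3L\ell/2}\}$. By (F2),
$$2L\ell\le\int_0^1\log\|YX\|\,d\theta\le2L\ell+o(\ell)-\tfrac12L\ell\,|\mathcal B_\ell|,$$
so $|\mathcal B_\ell|=o(1)$. The number of arcs is at most $8\ell$ because $\|YX\|^2$ is a real trigonometric polynomial of degree at most $4\ell$.

Let $w,w'$ be an orthonormal basis of $\mathbb C^2$. Then $YX=(Yw)(w^*X)+(Yw')(w'^*X)$. Since $\det X=1$, we have $|w'^*X|=|X^{-1}w|$. Therefore
$$\|YX\|\le\|X\|\,|Yw|+\|Y\|\,|X^{-1}w|.$$
The lemma follows from $\|X\|,\|Y\|\le e^{L\ell+o(\ell)}$. ∎

**Proposition 4.** *Fix $E\in\Sigma$ with $\hat L(E)>0$, and put $\tau=\hat L(E)/1000$. Then:*

1. *$L(E)=0$.*
2. *As $q\to\infty$, we have $\kappa_\theta(E+i\varepsilon)\ge e^{-o(q)}\varepsilon^{2/3}$, uniformly in $\theta$ and in $\varepsilon\in[e^{-\tau q},1]$.*

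No uniformity in $E$ will be needed.

*Proof.* **Step 1: an approximate Bloch wave.** Take $x$ and $\phi$ from (F1), and apply Lemma 3 to the dual with $\ell=\lfloor q/200\rfloor$. By the separation in (F3), an arc of length $h$ contains at most $2qh+1$ of any $q$ consecutive points $x+n\alpha$. So $\hat{\mathcal B}_\ell$ contains at most $q/25+o(q)$ of them.

For large $q$, we can therefore choose integers $-q/20\le n_-<0<n_+\le q/20$ with $x+n_\pm\alpha\notin\hat{\mathcal B}_\ell$. Since $|\phi_n|\le1$, Lemma 3 gives
$$|\phi_{n_\pm}|,\ |\phi_{n_\pm-1}|\le3e^{-\hat L(E)\ell/3}.$$

Let $\psi$ be the restriction of $\phi$ to $[n_-,n_+-1]$, extended by zero. Then $(\hat H_x-E)\psi$ has at most four nonzero entries, each of size at most $3be^{-\hat L(E)\ell/3}$. With $p(\theta)=\sum\psi_ne(n\theta)$, its Fourier series is
$$a\,e(x)p(\theta+\alpha)+a\,e(-x)p(\theta-\alpha)+(v(\theta)-E)p(\theta).$$
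Put $U(\theta)=\big(p(\theta),\,e(-x)p(\theta-\alpha)\big)^T$. This is a trigonometric polynomial of degree at most $q/20$. For large $q$, with $A$ taken at energy $E$, it satisfies
$$|A(\theta)U(\theta)-e(x)U(\theta+\alpha)|\le e^{-\tau q},\qquad 1\le\sup|U|\le q. \tag{8}$$
The lower bound holds because $\int_0^1p=\phi_0=1$.

**Step 2: proof of part 1.** Suppose $L=L(E)>0$. Let $K=\sup\|A\|$, choose $\delta>0$ with $K^\delta<e^\tau$, and now put $\ell=\lfloor\delta q\rfloor$. Iterating (8) for $\ell$ steps, forwards or backwards, produces an error of at most $\ell K^\ell e^{-\tau q}=o(1)$. Hence
$$|A_\ell(\theta)U(\theta)|,\ |A_\ell(\theta-\ell\alpha)^{-1}U(\theta)|\le2q .$$
By Lemma 3, $|p|\le e^{-\nu q}$ outside a set of measure $o(1)$, where $\nu=L\delta/4$. Also $|p|\le q$ everywhere.

Consider the polynomial $P(\zeta)=\sum\psi_n\zeta^{n+q}$. The Poisson kernel of the unit disc is bounded on the fixed circle $|\zeta|=e^{-\nu/2}$. By subharmonicity, $\log|P|\le-\nu q+o(q)$ on that circle. But the coefficient of $\zeta^q$ is $1$, so Cauchy's estimate gives $\max|P|\ge e^{-\nu q/2}$ there. This is a contradiction for large $q$.

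**Step 3: the Bloch wave is nowhere small.** Write $X\lesssim Y$ for $X\le e^{o(q)}Y$, uniformly in $\theta$, $n$ and $\varepsilon$. By part 1 and (F2), $\max_{j\le q}\sup_\theta\|A_j\|\lesssim1$ at energy $E$.

Given $\theta$, (F3) provides $0\le j<q$ with $|U(\theta+j\alpha)|\ge\frac12$. Iterating (8) for $j$ steps gives $\frac12\lesssim|U(\theta)|+qe^{-\tau q}$. Thus
$$1\lesssim|U(\theta)|\lesssim1\qquad\text{for all }\theta. \tag{9}$$

**Step 4: proof of part 2.** Now take $A$ at energy $z=E+i\varepsilon$, and put $U_n=U(\theta+n\alpha)$. Since $\varepsilon\ge e^{-\tau q}$, (8) gives
$$|A(\theta+n\alpha)U_n-e(x)U_{n+1}|\lesssim\varepsilon. \tag{10}$$
We show that the Weyl solution $w_n$ cannot decay quickly in the presence of $U_n$. Set
$$N^2=\sum_{n\ge1}|w_n|^2,\qquad y_n=|\det(w_n,U_n)|,\qquad h_n=|w_n|/|U_n|.$$
By (9), $y_n,h_n\lesssim|w_n|$, so both tend to zero as $n\to\infty$.

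Since $\det A=1$, (10) gives $|y_{n+1}-y_n|\lesssim\varepsilon|w_n|$. Telescoping, we get for every $n\ge1$
$$y_n^2\le2\sum_{k\ge n}y_k|y_k-y_{k+1}|\lesssim\varepsilon N^2.$$

Write $w_n=\chi U_n+w'$ with $w'\perp U_n$. Then $|w'|=y_n/|U_n|\lesssim y_n$, and (10) gives
$$|w_{n+1}-\chi e(x)U_{n+1}|\lesssim y_n+\varepsilon|w_n|.$$
Comparing both $h_n$ and $h_{n+1}$ with $|\chi|$, we find
$$|h_{n+1}-h_n|\lesssim y_n+\varepsilon|w_n|\lesssim\sqrt\varepsilon\,N .$$
Telescoping once more,
$$1\lesssim h_1^3\le3\sum_{n\ge1}h_n^2|h_n-h_{n+1}|\lesssim\sqrt\varepsilon\,N^3.$$
Hence $N^2\gtrsim\varepsilon^{-1/3}$, and (1) gives $\kappa_\theta\gtrsim\varepsilon^{2/3}$. ∎

## 6. A local bound on the singular part

**Lemma 5.** *Suppose $L=0$ on $\Sigma$. Then, for every $\theta$, $\operatorname{Re}G_\theta(x+i0)=0$ for almost every $x\in\Sigma$. Moreover, for every $z=E+i\varepsilon\in\mathbb C_+$,*
$$\mu_\theta^{\rm s}([E-\varepsilon,E+\varepsilon])\le6\varepsilon\,|G_\theta(z)|\,\omega_z(\mathbb R\setminus\Sigma).$$

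*Proof.* Put $\eta(z)=\omega_z(\mathbb R\setminus\Sigma)$. By (F4), for almost every $\theta$,
$$|\arg G_\theta(z)-\tfrac\pi2|\le\tfrac\pi2\eta(z)\qquad(z\in\mathbb C_+).$$
For fixed $z$, the left side is continuous in $\theta$, so the inequality holds for every $\theta$. Taking boundary values proves the first assertion.

Now fix $\theta$ and $z$, write $G=G_\theta$ and $\eta=\eta(z)$, and let $g=\log(-iG/|G(z)|)$. Then $\operatorname{Re}g(z)=0$ and $|\operatorname{Im}g|\le\pi/2$. Also $\operatorname{Im}g=0$ almost everywhere on $\Sigma$. Harmonic conjugation is a contraction on $L^2(\omega_z)$, by Parseval's identity in the disc. Therefore
$$\int\operatorname{Re}g\,d\omega_z=0,\qquad\int(\operatorname{Re}g)^2d\omega_z\le\int(\operatorname{Im}g)^2d\omega_z\le\frac{\pi^2}4\eta .$$
Cauchy–Schwarz on $\mathbb R\setminus\Sigma$ now gives $\int_\Sigma\operatorname{Re}g\,d\omega_z\ge-\pi\eta/2$.

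Almost everywhere on $\Sigma$ we have $\operatorname{Im}G=|G(z)|e^{\operatorname{Re}g}\ge|G(z)|(1+\operatorname{Re}g)$. Hence
$$\int\operatorname{Im}G(x+i0)\,d\omega_z(x)\ge(1-3\eta)|G(z)|.$$
The left side is the contribution of the absolutely continuous part of $\mu_\theta$ to $\operatorname{Im}G(z)$. Since $\operatorname{Im}G(z)\le|G(z)|$, the singular part satisfies
$$\int\frac{\varepsilon\,d\mu_\theta^{\rm s}(x)}{|x-z|^2}\le3\eta|G(z)|.$$
The integrand is at least $1/(2\varepsilon)$ on $[E-\varepsilon,E+\varepsilon]$, which proves the bound. ∎

## 7. Proof of the theorem

### The subcritical case $a>b$

Here $\hat L\ge\gamma>0$ by (F2). So Proposition 4 applies at every $E\in\Sigma$, with $e^{-\tau q}\le\varepsilon_q$. In particular $L=0$ on $\Sigma$, and Lemma 5 applies.

Write $\varepsilon=\varepsilon_q$ and $r=r_q$, and define the closed sets
$$\Sigma_q=\{E\in\Sigma:\ \kappa_\theta(E+iy)\ge y^{3/4}\text{ for all }\theta\text{ and for }y\in\{\varepsilon,r\}\}.$$
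Both $\varepsilon$ and $r$ are exponentially small in $q$. So by Proposition 4, each $E\in\Sigma$ lies in $\Sigma_q$ for all large $q$. Fix $\theta$. By Fatou's lemma, it suffices to show that $\mu_\theta^{\rm s}(\Sigma_q)\to0$.

Apply Proposition 2 to the four dual functions $\hat f_j$, and let $Z_q$ be the union of the four resulting sets. It has $O(q)$ points.

*Energies within $r$ of $Z_q$.* This part of $\Sigma_q$ is covered by $O(q)$ intervals $[E-r,E+r]$ with $E\in\Sigma_q$. By (2), each satisfies
$$\mu_\theta([E-r,E+r])\le2r\operatorname{Im}G_\theta(E+ir)\le Cr^{1/4}.$$

*The remaining energies.* Let $E\in\Sigma_q$ with $\operatorname{dist}(E,Z_q)\ge r$, and let $z=E+i\varepsilon$. Proposition 2 gives
$$\hat\xi_j(z)=n_j+O(\varepsilon^{4/5}),\qquad n_j\in\{0,1\}.$$
We claim that $k=\sum n_j$ is zero when $q$ is large.

If $k\geq 1$, then $n_j+(1-k)/2\le0$ for some $j$: take one with $n_j=0$ if $k\le3$, and any $j$ if $k=4$. The identity (4) then gives $\xi_j(z)\le C\varepsilon^{4/5}$. But (3) and the definition of $\Sigma_q$ give $\xi_j(z)\ge c\varepsilon^{3/4}$. These bounds are incompatible for large $q$, independently of $E$, which proves the claim.

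By (5), it follows that $\omega_z(\mathbb R\setminus\Sigma)\le\hat S(z)\le C\varepsilon^{4/5}$. By (2), $|G_\theta(z)|\le C\varepsilon^{-3/4}$. Lemma 5 yields
$$\mu^{\rm s}_\theta([E-\varepsilon,E+\varepsilon])\le C\varepsilon^{1+1/20}.$$
The remaining energies are covered by $O(1/\varepsilon)$ such intervals.

Adding the two contributions,
$$\mu_\theta^{\rm s}(\Sigma_q)\le Cq\,r^{1/4}+C\varepsilon^{1/20}\le Cq\,\varepsilon_q^{1/20}\longrightarrow0 .$$
Thus every $\mu_\theta$ is absolutely continuous.

### The critical case $a=b$

Here $L=\hat L$, so part 1 of Proposition 4 forces $L=0$ on $\Sigma$. By Lemma 5, each $G_\theta$ is purely imaginary and nonzero almost everywhere on $\Sigma$. Also $\xi_j=\hat\xi_j$, so (4) gives $S\equiv1$.

The following statements hold almost everywhere on $\Sigma$. At the phases $\theta_{00}=0$ and $\theta_{01}=\frac12$, formula (2) gives $f_{0t}=-1/G_{\theta_{0t}}$. Hence $\xi_{00}=\xi_{01}=\frac12$, and $S=1$ forces $\xi_{10}=0$. So $f_{10}$ is real, and therefore $m_\theta$ is real at $\theta=-\alpha/2$. For this phase the difference equation gives
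$$m_{-\theta}=m_{\theta+\alpha}=\frac{v(\theta+\alpha)-z}{a}-\frac1{m_\theta},$$
so $m_{-\theta}$ is real too. By (2), $G_\theta$ is real.

A nonzero number cannot be both real and purely imaginary. Hence $|\Sigma|=0$, and every $\mu_\theta$ is singular.

### The supercritical case $a<b$

Fix $\theta$ and apply Proposition 2 to $f_{1,\theta}$. Since $\sum_qq\,r_q<\infty$, the Borel–Cantelli lemma shows that almost every $E\in\Sigma$ is at distance at least $r_q$ from the exceptional set for all large $q$. Therefore $f_{1,\theta}$, and with it $m_\theta$, has real boundary values almost everywhere on $\Sigma$. The same holds for $m_{-\theta}$.

By (2), $\operatorname{Im}G_\theta(E+i0)=0$ almost everywhere on $\Sigma$. So $\mu_\theta$ is singular. This completes the proof of the theorem. ∎

**Remark.** The identity also recovers the Aubry–André formula for $|\Sigma|$, which checks its signs and constants. Let $a>b$. The subcritical argument and Borel–Cantelli give $\hat S=0$ almost everywhere on $\Sigma$. Almost everywhere off $\Sigma$, $\hat S$ is a positive odd integer, and (4) gives $2-\hat S=S\ge0$, so $\hat S=1$ there. Thus $1-\hat S(z)=\omega_z(\Sigma)$. Letting $z\to i\infty$ in (7) gives $|\Sigma|=2D_1=4(a-b)$.
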